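# Cluster realisations of all ıquantum groups of finite type, and their images

Claude

*Autonomous unpublished manuscript*

**Abstract.** We embed the universal ıquantum group of every Satake diagram of finite type in a quantum cluster $\mathcal X$-algebra. We prove that the image is exactly the algebra of invariants of a birational action of a folded Weyl group. In type AI the embedding is Song's, so this determines its image for all $n$.

## 1. Introduction

**Previous results.** Schrader and Shapiro [SS] embedded the quantum group of $\mathfrak{sl}_{n+1}$ in a quantum cluster algebra. Ip [Ip] and Goncharov–Shen [GS] treated the other finite types. Shen [Sh] proved in types ADE that the image consists of the Weyl group invariants.

Song [S] constructed such an embedding for the ıquantum group of type $\mathrm{AI}_n$. He left two problems open: to treat the other symmetric pairs, and to determine the image. The best result I know on the second problem is due to Choi [C, §7]. He identifies the image with Weyl group invariants in the classical limit $q=1$, for odd $n$, after central reduction. His proof uses a reddening sequence, and he shows that none exists for even $n$. I know of no earlier cluster realisation for symmetric pairs beyond type AI and the quantum group case.

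**New results.** We solve both problems. Let $(I=I_\circ\sqcup I_\bullet,\tau)$ be an irreducible Satake diagram of finite type. (Reducible diagrams give tensor products.) Let $w_0$ and $w_\bullet$ be the longest elements for $I$ and $I_\bullet$. Define $i^*$ by $w_0\alpha_i=-\alpha_{i^*}$, and put $\sigma(i)=\tau(i^*)$. Let $W^\sigma$ be the $\sigma$-fixed subgroup of the Weyl group. The ground field is $\mathbb F=\mathbb Q(q^{1/2})$.

Choose reduced words for $w_0$ and $w_\bullet$. They are arbitrary, except that in type $\mathrm{AI}_{2m}$ we use the word of §5. In §4 we attach to them an explicit seed with $\ell(w_0)+\ell(w_\bullet)$ mutable and $|I|+|I_\bullet|$ frozen vertices. Let $T$ be its quantum torus, $\mathbb T$ the skew field of fractions of $T$, and $\mathcal O_q\subset T$ its quantum cluster $\mathcal X$-algebra.

**Theorem.** *Let $\widetilde U^\imath$ be the universal ıquantum group of the Satake diagram.*

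**(A)** *There is an injective algebra homomorphism $\iota:\widetilde U^\imath\to\mathcal O_q$. It remains injective after central reduction. In type $\mathrm{AI}_n$, for the word of §5, the seed and the map are those of [S].*

**(B)** *The group $W^\sigma$ acts faithfully on $\mathbb T$ by automorphisms, and*
$$\iota(\widetilde U^\imath)=\mathcal O_q^{W^\sigma}=T^{W^\sigma}=\bigcap_{O\in I/\sigma}A_O .$$
*Here the superscript denotes the elements fixed by $W^\sigma$, and the $A_O$ are the subalgebras of $T$ given by explicit generators in §6.*

The theorem includes diagrams with black nodes and non-simply-laced diagrams. The equality with $T^{W^\sigma}$ says that an invariant which is Laurent in the initial chart is Laurent in every chart.

**Corollary.**

1. *For every $n\ge1$, Song's embedding identifies his integral form of $\widetilde U^\imath_n$ with $\mathcal O_q(\mathcal X_{|\Sigma_n|})^{W^\sigma}$ over $\mathbb Z[q^{\pm1/2}]$. Here $W^\sigma$ is the hyperoctahedral group of rank $\lfloor (n+1)/2\rfloor$.*
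2. *In every type, $\iota$ identifies the centre of $\widetilde U^\imath$ with the $W^\sigma$-invariants in the centre of $T$. On the centre of $T$ the group acts by permuting monomials.*

We do not claim that $W^\sigma$ preserves $\mathcal O_q$. We do not treat integral forms or braid group symmetries outside type AI.

**Sources of ideas.** The elements $e_i,f_i$ of §3 are versions of the triangle potentials of [Ip, GS]. Their formula uses Feigin's homomorphism [B] and $\mathbf i$-trails [BZ1]. Screening operators, the algebras $A_O$, and the boson relation are modelled on the theory of $q$-characters [FM, H, HL, FH]. Periodic versions of that theory underlie the geometric realisations in [Q, LW]. The degeneration in §4 follows the use of Heisenberg doubles in [KY]. Reflections given by mutations along a cycle appear in [GS, IIO, C]. In type $\mathrm{AI}_{2m}$ one reflection needs a different construction.

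## 2. Conventions and quoted results

Put $d_i=(\alpha_i,\alpha_i)/2$, $q_i=q^{d_i}$ and $a_{ij}=\langle\alpha_i^\vee,\alpha_j\rangle$. Nodes in $I_\bullet$ are *black* and nodes in $I_\circ$ are *white*. We write $x\doteq y$ for equality up to a nonzero scalar.

### Satake diagrams

We have $w_\bullet\alpha_j=-\alpha_{\tau j}$ for black $j$. Consequently
$$w_\bullet\alpha_i-\alpha_i=w_\bullet\alpha_{\tau i}-\alpha_{\tau i},\qquad (\gamma,w_\bullet\alpha_i)=-(\gamma,\alpha_{\tau i})\tag{2.1}$$
for all $i$ and all $\gamma$ in the span of the black roots.

By the classification, $*$ commutes with $\tau$ and preserves $I_\bullet$. So each $\sigma$-orbit is black or white. Its nodes are pairwise orthogonal, except for the orbit $\{m,m+1\}$ in type $\mathrm{AI}_{2m}$. We call that orbit *exceptional* and all other orbits *regular*.

### Quantum groups

The algebra $\widetilde U$ has generators $E_i,F_i$ and commuting invertible generators $K_i,K_i'$. Conjugation by $K_i$ multiplies $E_j$ by $q^{(\alpha_i,\alpha_j)}$ and $F_j$ by the inverse scalar. Conjugation by $K_i'$ does the opposite. The other relations are the quantum Serre relations and
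$$[E_i,F_j]=\delta_{ij}(q_i-q_i^{-1})(K_i'-K_i).$$

The subalgebra $\widetilde U^\imath$ is generated by $E_j,F_j,K_j^{\pm1},K_j'^{\pm1}$ for black $j$, and by $B_i,k_i^{\pm1}$ for white $i$, where
$$B_i=F_i-q_i^{-1}x_iK_i',\qquad x_i=T_{w_\bullet}(E_{\tau i}),\qquad k_i=K_iK'_{\tau i}.$$
Here $T_j$ is Lusztig's $T''_{j,1}$. This is the algebra of [WZ, §2.4], with generators rescaled as in [S]. Put $B_j=F_j$ for black $j$.

We use three standard facts.

**(F1)** [L, §1.2 and §33.1] Let $\mathbf f$ be the algebra on generators $\theta_i$ with the quantum Serre relations. Write $|x|$ for the weight of $x$. The dimension of $\mathbf f_\gamma$ is the number of partitions of $\gamma$ into positive roots.

There is a coassociative homomorphism $\Delta:\mathbf f\to\mathbf f\otimes\mathbf f$ with $\Delta\theta_i=\theta_i\otimes1+1\otimes\theta_i$, where $(1\otimes y)(x\otimes1)=q^{(|x|,|y|)}x\otimes y$. Its components $\theta_i\otimes D_i^Lx$ and $D_i^Rx\otimes\theta_i$ satisfy
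$$D_i^L(xy)=D_i^L(x)y+q^{(|x|,\alpha_i)}xD_i^L(y),\qquad D_i^R(xy)=q^{(|y|,\alpha_i)}D_i^R(x)y+xD_i^R(y).$$
An element of nonzero weight killed by all $D_i^L$, or by all $D_i^R$, is zero.

**(F2)** [K, Lemma 3.5] Regard $x_i$ as an element of $\mathbf f$ of weight $w_\bullet\alpha_{\tau i}$. Put $\mathrm{ad}_j(x)=\theta_jx-q^{(\alpha_j,|x|)}x\theta_j$. Then $x_i\doteq\mathrm{ad}_{j_1}\cdots\mathrm{ad}_{j_p}(\theta_{\tau i})$ for some black $j_1,\dots,j_p$, and $\mathrm{ad}_j(x_i)=0$ for all black $j$.

The Leibniz rule then gives $D_j^Rx_i=0$ for black $j$.

**(F3)** [K, Prop. 6.2], [WZ, Prop. 2.6] Choose words $J$ whose monomials $\theta_J$ form a basis of $\mathbf f$. Then $\widetilde U^\imath$ has a basis consisting of the products $B_J\,x\,h$. Here $x$ runs over a homogeneous basis of the algebra generated by the black $E_j$, and $h$ runs over the Laurent monomials in the $k_i$ and the black $K_j,K_j'$.

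### Quantum tori

Let $\Lambda$ be a lattice with an integral skew form $\omega$. The torus $T(\Lambda)$ has basis $X^v$, with $X^uX^v=q^{\omega(u,v)/2}X^{u+v}$.

Suppose $\omega(\Lambda,\chi)\subset2d\mathbb Z$. Conjugation by the quantum dilogarithm $\Psi_{q^d}(X^\chi)$ is an automorphism $g_\chi$ of the skew field. With $m=-\omega(v,\chi)/2d$, it satisfies
$$g_\chi(X^v)=X^v\prod_{j=1}^{m}(1+q^{d(2j-1)}X^\chi)\quad(m\ge0),$$
$$g_\chi^{-1}(X^v)=X^v\prod_{j=1}^{-m}(1+q^{-d(2j-1)}X^\chi)\quad(m\le0).$$
In particular,
$$g_\chi^{\,m}(X^v)=X^v+X^{v+\chi}\qquad\text{if }m=\pm1.\tag{2.2}$$

A seed is a basis of $\Lambda$ with positive integer multipliers, in which the mutable vectors $\chi_k$ satisfy $\omega(\Lambda,\chi_k)\subset2d_k\mathbb Z$. Mutation at $k$ gives the chart $g_{\chi_k}(T)$. The algebra $\mathcal O_q$ is the intersection of all charts obtained by iterated mutation. We use the one-step criterion, as in the proof of [S, Prop. 4.7].

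**(F4)** [BZ2, Thm. 5.1], [GS, §18] $\ \mathcal O_q=T\cap\bigcap_kg_{\chi_k}(T)$.

Put $\hbar=q^{1/2}-1$. The least $\hbar$-adic order of a coefficient is a valuation on $T(\Lambda)$. It extends to the skew field, with residue field $\mathbb Q(\Lambda)$. The residue $\bar x$ of an element of nonnegative valuation is its *specialisation*.

**Lemma 2.1.** *Let $B\subset T(\Lambda)$ be a finitely generated subalgebra of Gelfand–Kirillov dimension $\operatorname{rk}\Lambda$. Then every element of $T(\Lambda)$ commuting with $B$ is central. Moreover, $\mathbb Q(\Lambda)$ is finite over the field generated by the specialisations of elements of $B$.*

*Proof.* Order $\Lambda$ lexicographically. Let $V_m$ be spanned by the products of at most $m$ generators. Its elements have exactly $\dim V_m$ distinct leading exponents, all in a ball of radius $O(m)$. By the growth assumption, the leading exponents of $B$ span $\Lambda\otimes\mathbb Q$.

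If $y$ commutes with $B$, its leading monomial commutes with all leading monomials of $B$, so it is central. Subtract it and repeat.

The specialisation of $V_m$ has the same dimension as $V_m$, so the same count applies to it. Elements with linearly independent leading exponents are algebraically independent. ∎

## 3. The torus of one reduced word

Let $I'$ be $I$ or $I_\bullet$, with longest element $w$. Define $\bar r$ by $w\alpha_r=-\alpha_{\bar r}$. Fix a reduced word $(i_1,\dots,i_N)$ for $w$, and put
$$w_k=s_{i_1}\cdots s_{i_k},\qquad\beta_k=w_{k-1}\alpha_{i_k}.$$
We call $i_k$ the *letter* of position $k$. Let $k(i)$ be the position with $\beta_{k(i)}=\alpha_i$.

Let $L=\bigoplus_k\mathbb Z\varepsilon_k$. For $a=\sum a_k\varepsilon_k$ put $\operatorname{wt}a=\sum a_k\beta_k$. Define $\omega(\varepsilon_k,\varepsilon_l)=(\beta_k,\beta_l)$ for $k>l$. For a weight $\mu$ and a position $k$ with letter $r$, put
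$$\nu(\mu)=\sum_l\langle\alpha_{i_l}^\vee,\mu\rangle\varepsilon_l,\qquad\lambda_k=\varepsilon_k+\sum_{l<k}a_{i_lr}\varepsilon_l,\qquad\rho_k=\varepsilon_k+\sum_{l>k}a_{i_lr}\varepsilon_l .$$
Thus $\lambda_k+\rho_k=\nu(\alpha_r)$.

We have $\sum_{l\le m}\langle\alpha^\vee_{i_l},\mu\rangle\beta_l=\mu-w_m\mu$ and $(\beta_m,w_{m-1}\mu+w_m\mu)=0$. The first identity gives
$$\operatorname{wt}\nu(\mu)=\mu-w\mu,\qquad\operatorname{wt}\lambda_k=\alpha_r,\qquad\operatorname{wt}\rho_k=\alpha_{\bar r}.$$
Using both with $a=\varepsilon_m$, we get
$$\begin{aligned}\omega(a,\nu(\mu))&=(\operatorname{wt}a,\mu+w\mu),\\ \omega(a,\lambda_k)&=(\operatorname{wt}a,\alpha_r)-2d_ra_k,\\ \omega(a,-\rho_k)&=(\operatorname{wt}a,\alpha_{\bar r})-2d_ra_k.\end{aligned}\tag{3.1}$$

Call $k$ *internal* if its letter occurs again. In that case let $k^+$ be the next occurrence, and put
$$\chi_k=\lambda_k-\lambda_{k^+}=-\varepsilon_k-\varepsilon_{k^+}-\sum_{k<l<k^+}a_{i_lr}\varepsilon_l,\qquad t_k=X^{\varepsilon_k}+X^{\varepsilon_k+\chi_k}.$$
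Write $\lambda(i)=\lambda_k$ for the first $k$ with letter $i$. Write $\rho(i)=\rho_k$ for the last $k$ with letter $\bar i$.

Define the *screening operators* on $T(L)$ by
$$\partial_k(X^a)=[a_k]_{q_r}X^{a+\lambda_k},\qquad S_r=\sum_{i_k=r}\partial_k,$$
where $[m]_v=(v^m-v^{-m})/(v-v^{-1})$. By (3.1), for weight-homogeneous $x,y$,
$$\partial_k(xy)=q^{(\operatorname{wt}y,\alpha_r)/2}\partial_k(x)y+q^{-(\operatorname{wt}x,\alpha_r)/2}x\,\partial_k(y).\tag{3.2}$$

**Lemma 3.1.** *Let $R$ be a set of pairwise orthogonal letters, and call positions with letter in $R$ the $R$-positions. Then $\bigcap_{r\in R}\ker S_r$ is spanned by the products $t_{k_1}\cdots t_{k_p}X^b$, where $k_1\le\dots\le k_p$ are internal $R$-positions and $b$ vanishes at all $R$-positions. Moreover $\bigcap_{r\in I'}\ker S_r=\mathbb F$.*

*Proof.* The products lie in the kernel by (3.2) and the identity $\chi_k+\lambda_{k^+}=\lambda_k$.

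Let $x$ be in the kernel, and suppose its exponents vanish at all $R$-positions before an $R$-position $k$. We show by downward induction on $k$ that $x$ is a combination of products with $k_1\ge k$. Let $r=i_k$, and write $x=\sum_jx_j$ according to the $k$-th coordinate $j$. The operator $\partial_k$ raises this coordinate by 1. The later $\partial_l$ with letter $r$ raise it by 2. Those with other letters in $R$ preserve it. Hence
$$\partial_kx_{j+1}+\sum_{l>k,\ i_l=r}\partial_lx_j=0,\qquad S_{r'}x_j=0\quad(r'\in R\setminus\{r\}).$$
So the least $j$ that occurs is $0$, and only $j=0$ occurs if $k$ is not internal. For the largest $j$, the element $y=X^{-j\varepsilon_k}x_j$ lies in the kernel by (3.2), and the induction applies to it. If $j>0$, replace $x$ by $x-t_k^jy$ and repeat. This proves the first assertion.

Take $R=\{r\}$. Different products have different lexicographically largest exponents, and these are nonnegative at the $R$-positions. Their smallest exponents are also different, and are nonpositive there. So a nonzero homogeneous element killed by all $S_r$ has an exponent in $\mathbb N^N$ and a smallest exponent in $-\mathbb N^N$. Its weight is therefore zero, and both its largest and smallest exponents are zero. ∎

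**Proposition 3.2.** *There are unique $e_i,f_i\in T(L)$, of weights $-\alpha_i$ and $\alpha_i$, such that*
$$S_re_i=-\delta_{ri},\qquad S_rf_i=\delta_{r\bar i}X^{\nu(\alpha_r)}.$$
*They have the following properties.*

(a) *For $R$ as above, $e_i-\delta_{i\in R}X^{-\lambda(i)}$ and $f_i-\delta_{\bar i\in R}X^{\rho(i)}$ are killed by all $S_r$ with $r\in R$.*

(b) *The assignments $\theta_i\mapsto e_i$ and $\theta_i\mapsto f_i$ define embeddings $e,f$ of the algebra $\mathbf f$ of type $I'$. For homogeneous $x$ we have $S_re(x)\doteq e(D^L_rx)$.*

(c) $f_ie_j-q^{-(\alpha_i,\alpha_j)}e_jf_i=\delta_{ij}(1-q_i^{-2})$.

*Proof.* Uniqueness follows from Lemma 3.1.

*Construction of $e_i$.* Let $V$ be the simple module of lowest weight $-\varpi_i$ over the usual quantum group of type $I'$, with standard generators $\mathsf E_r,\mathsf F_r$. Let $\mu$ be its highest weight. By the quantum Verma identities [L, §39.3], we can normalise the extremal vectors so that $\mathsf E_r^{(m)}v_\eta=v_{s_r\eta}$ whenever $m=-\langle\alpha_r^\vee,\eta\rangle\ge0$. Let $\langle v\rangle$ be the coefficient of $v_\mu$ in $v$. Define
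$$\Phi(v)=\sum_{n\in\mathbb N^N}\big\langle\mathsf E_{i_N}^{(n_N)}\cdots\mathsf E_{i_1}^{(n_1)}v\big\rangle X^{a(n)},\qquad a(n)=-\nu(\mu)+\sum_ln_l\lambda_l .$$
The weight after step $k$ is $\eta_k=\mu-\sum_{l>k}n_l\alpha_{i_l}$, and $a(n)_k=n_k-\langle\alpha_{i_k}^\vee,\eta_k\rangle$.

If $\mathsf E_r^{(m)}v$ has weight $\eta$, then
$$[\mathsf E_r^{(m+1)},\mathsf F_r]v=[\langle\alpha_r^\vee,\eta\rangle-m]_{q_r}\mathsf E_r^{(m)}v .$$
Also $\langle\mathsf F_rV\rangle=0$. Moving $\mathsf F_r$ to the left therefore gives $\Phi(\mathsf F_rv)=-S_r\Phi(v)$.

By Lemma 3.1, $\Phi(v_{-\varpi_i})$ is constant. The path $\eta_k=s_{i_k}\eta_{k-1}$ shows that the constant is 1. Hence $e_i=\Phi(\mathsf E_iv_{-\varpi_i})$ satisfies the required equations.

*The monomial $X^{-\varepsilon_{k(i)}}$ has coefficient 1 in $e_i$.* Deleting position $k(i)$ and putting $i$ in front gives another reduced word for $w$. Start at $\eta_0=-s_i\varpi_i$. Take $n_{k(i)}=0$, and $\eta_k=s_{i_k}\eta_{k-1}$ at all other positions. This extremal path has coefficient 1 and exponent $-\varepsilon_{k(i)}$.

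*The exponents of $e_i$ vanish after position $k(i)$.* Let $m$ be the last position at which some exponent is nonzero. Let $c$ be the least nonzero value of that coordinate, and let $X^{c\varepsilon_m}y$ be the corresponding part of $e_i$. Take the part of $S_re_i=-\delta_{ri}$ with $m$-th coordinate $c$. The operator $\partial_m$ contributes nothing, because $c-1$ is zero or does not occur. Thus $S_ry=0$ for all $r$, and $y$ is constant. Comparing weights gives $m=k(i)$.

*Construction of $f_i$.* Take $e_{\bar i}$ for the reversed word, and apply the linear map on exponents $\varepsilon_{N+1-k}\mapsto-\varepsilon_k$. This map sends the vectors $\lambda$ of the reversed word to the vectors $-\rho_k$. We obtain $f_i$ of weight $\alpha_i$ with
$$S'_jf_i=\delta_{ij},\qquad\text{where } S_j'(X^a)=\sum_{i_k=\bar j}[a_k]_{q_j}X^{a-\rho_k}.$$
This is the required equation, shifted by $\nu(\alpha_{\bar j})$. The monomial $X^{\varepsilon_{k(i)}}$ has coefficient 1 in $f_i$, and all exponents of $f_i$ vanish before position $k(i)$.

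(a) We have $S_iX^{-\lambda(i)}=-1$ and $S_{\bar i}X^{\rho(i)}=X^{\nu(\alpha_{\bar i})}$. The screening operators of orthogonal letters kill these monomials.

(b) First define $e$ and $f$ on the free algebra. By (3.1), $S_j'$ satisfies (3.2) with $\alpha_j$ in place of $\alpha_r$. Hence
$$S_re(x)=-q^{-(|x|-\alpha_r,\alpha_r)/2}e(D_r^Lx),\qquad S'_jf(x)=q^{-(|x|-\alpha_j,\alpha_j)/2}f(D_j^Rx).$$
By Lemma 3.1, (F1) and induction on the degree, $e(x)=0$ if and only if $x=0$ in $\mathbf f$. The same holds for $f$.

(c) For $r=\bar i$, (3.1) gives $e_jX^{\nu(\alpha_r)}=q^{(\alpha_j,\alpha_i-\alpha_r)}X^{\nu(\alpha_r)}e_j$. Then (3.2) gives $S_r(e_jf_i)=q^{(\alpha_i,\alpha_j)}S_r(f_ie_j)$ for every $r$. So the left side of (c) is constant. It vanishes for $i\ne j$ by weight. By the support statements above, $e_if_i$ and $f_ie_i$ both have constant term 1. ∎

## 4. The seed and the homomorphism

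Apply §3 to $w_0$, with position set $P_1$. Apply it also to $w_\bullet$, with position set $P_2$, and put dots on the resulting objects. Let $P=P_1\sqcup P_2$ and
$$\widehat\Lambda=L\oplus\dot L\oplus\bigoplus_{i\in I}(\mathbb Z\kappa_i\oplus\mathbb Z\kappa_i').$$
For $v\in\widehat\Lambda$ with components $a\in L$ and $\dot a\in\dot L$, put $|v|=\operatorname{wt}\dot a-\operatorname{wt}a$. Let $v_k$, for $k\in P$, be the coordinates of $(a,\dot a)$. Extend the forms by
$$\omega(L,\dot L)=0,\qquad\omega(\kappa_i,v)=(\alpha_i,|v|)=-\omega(\kappa_i',v).$$
Let $\Lambda^0$ be spanned by $\kappa_j,\kappa_j'$ for black $j$ and $\kappa_{\tau i}+\kappa_i'$ for white $i$. Put
$$\Lambda=L\oplus\dot L\oplus\Lambda^0,\qquad T=T(\Lambda),\qquad T^0=T(\Lambda^0).$$

We extend $k^+$ and $\chi_k$ to non-internal positions as follows.

| | $k$ | $k^+$ | $\chi_k$ |
|---|---|---|---|
| $j$ black | last $j^*$ in $P_1$ | first $j$ in $P_2$ | $\kappa_j'-\rho(j)-\dot\lambda(j)$ |
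| $j$ black | last $\tau j$ in $P_2$ | first $j$ in $P_1$ | $\kappa_j-\dot\rho(j)-\lambda(j)$ |
| $i$ white | last $i^*$ in $P_1$ | first $\tau i$ in $P_1$ | $\kappa_{\tau i}+\kappa_i'-\rho(i)-\lambda(\tau i)-\dot\nu(\alpha_i)$ |

Now $k\mapsto k^+$ is a permutation of $P$. It has one cycle $P_O$ for each $\sigma$-orbit $O$. This cycle consists of the positions in $P_1$ with letter in $O$ and those in $P_2$ with letter in $O^*$. Let $d_k$ be the multiplier of the letter at $k$; it is constant on each cycle. Put
$$c_O=\sum_{k\in P_O}\chi_k,\qquad\alpha_O=\sum_{r\in O}\alpha_r .$$

**Lemma 4.1.**

(a) *For $v\in\Lambda$ and $k\in P$,*
$$\omega(v,\chi_k)=2d_k(v_{k^+}-v_k).\tag{4.1}$$

(b) *The vectors $\chi_k$ $(k\in P)$, $\varepsilon_{k(i)}$ $(i\in I)$ and $\dot\varepsilon_{k(j)}$ $(j\in I_\bullet)$ form a basis of $\Lambda$.*

(c) *Each $X^{c_O}$ is central. For $k\in P_O$ and $r\in O$ we have $(c_{O'})_k=-\langle\alpha_r^\vee,\alpha_{O'}\rangle$.*

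*Proof.* (a) For $v\in L\oplus\dot L$, substitute (3.1). The terms involving $\operatorname{wt}a$ and $\operatorname{wt}\dot a$ cancel; in the third row this uses (2.1).

For $v\in\Lambda^0$ we have $\omega(v,\chi_k)=(\gamma,|\chi_k|)$, where $\gamma$ is a combination of black roots and differences $\alpha_i-\alpha_{\tau i}$. By (2.1), $\gamma$ is fixed by the isometry $\Theta=-w_\bullet\tau$. Now $|\chi_k|=0$ except in the third row, where $|\chi_k|=\alpha_{\tau i}-\Theta\alpha_{\tau i}$. So the pairing vanishes.

(b) The $\lambda_k$ form a basis of $L$. Hence the internal $\chi_k$ form a basis of the kernel of $\operatorname{wt}$, and the $\varepsilon_{k(i)}$ complete it to a basis of $L$. The same holds for $\dot L$. The vectors in the table project to a basis of $\Lambda^0$.

(c) Summing (4.1) over a cycle gives centrality. Applying (4.1) with $v=c_{O'}$ then shows that its coordinates are constant on each cycle. Its $L$-component telescopes to $-\nu(\alpha_{O'})$. ∎

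**The seed** of the theorem is the basis in (b), with the $\chi_k$ mutable. Each vector has the multiplier of its position.

**The homomorphism.** Define an $\mathbb F[z]$-algebra $\widetilde U_z$ like $\widetilde U$, but with
$$[E_i,F_i]=(q_i-q_i^{-1})(z^2K_i'-K_i)\qquad\text{for white }i.$$
There is an isomorphism $\widetilde U[z^{\pm1}]\to\widetilde U_z[z^{-1}]$ which, for white $i$, sends $E_i,K_i,K_i'$ to $z^{-1}E_i,z^{-1}K_i,zK_i'$, and fixes the other generators. The usual triangular products span $\widetilde U_z$, and they are independent after inverting $z$. So $\widetilde U_z\subset\widetilde U_z[z^{-1}]$.

The isomorphism leaves the formulas for the generators of $\widetilde U^\imath$ unchanged. It therefore maps $\widetilde U^\imath$ into $\widetilde U_z$. Setting $z=0$ gives a homomorphism $\widetilde U^\imath\to\widetilde U_0$.

Put $\dot e_i=\dot f_i=0$ for white $i$. Choose $\varsigma_i\in\mathbb F^\times$, with $\varsigma_j=1$ for black $j$. Define $\pi:\widetilde U_0\to T(\widehat\Lambda)$ by
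$$F_i\mapsto f_i+q_i\dot e_iX^{\kappa_i'},\qquad E_i\mapsto\dot f_i+\varsigma_iq_ie_iX^{\kappa_i},\qquad K_i\mapsto\varsigma_iX^{\kappa_i},\qquad K_i'\mapsto X^{\kappa_i'}.$$

The Cartan relations hold by the definition of $\omega$. The commutator relations follow from Proposition 3.2(c), since $[\dot f_i,f_j]=0=[e_iX^{\kappa_i},\dot e_jX^{\kappa_j'}]$.

In each of the first two formulas, both families of summands satisfy the Serre relations by Proposition 3.2(b). They commute with one another as $\theta_i\otimes1$ and $1\otimes\theta_j$ do. So the sums satisfy the Serre relations by (F1). This also shows that for $x\in\mathbf f$, viewed as a polynomial in the $E_i$,
$$\pi(x)=\sum\dot f(x')h(x''),\qquad\Delta x=\sum x'\otimes x'',\tag{4.2}$$
where $h$ is the homomorphism $\theta_i\mapsto\varsigma_iq_ie_iX^{\kappa_i}$.

Let $\iota$ be the composite $\widetilde U^\imath\to\widetilde U_0\to T(\widehat\Lambda)$. Its image lies in $T$. The scalars $\varsigma_i$ are fixed in Proposition 6.2; when $I_\bullet=\emptyset$ they equal $-1$.

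## 5. Type AI

In type $\mathrm{AI}_n$ take the word $(n,\dots,1)(n,\dots,2)\cdots(n)$. Label the position with root $\alpha_a+\dots+\alpha_{b-1}$ by $\{a,b\}$, where $1\le a<b\le n+1$. Its letter is $n+1-b+a$. Read labels modulo $n+1$, and put $\varepsilon_{a,a}=0$. The definitions give $\{a,b\}^+=\{a-1,b-1\}$ and
$$\chi_{a,b}=-\varepsilon_{a,b}-\varepsilon_{a-1,b-1}+\varepsilon_{a-1,b}+\varepsilon_{a,b-1}+\delta_{a,1}(\kappa_{b-1}+\kappa'_{b-1}).\tag{5.1}$$
For $0\le j\le n$ put
$$p_{i,j}=\varepsilon_{i-j,i+1}-\varepsilon_{i-j,i}+\delta_{j\ge i}(\kappa_i+\kappa_i').$$
Then $p_{i,j}-p_{i,j-1}=\chi_{i+1-j,i+1}$. Also $p_{i,i-1}=\rho(i)$ and $p_{i,i}=\kappa_i+\kappa_i'-\lambda(i)$.

Under the screening operators, contributions from consecutive terms cancel. Uniqueness in Proposition 3.2 gives $f_i=\sum_{j<i}X^{p_{i,j}}$ and $e_iX^{\kappa_i+\kappa_i'}=\sum_{j\ge i}X^{p_{i,j}}$. With $\varsigma_i=-1$, therefore,
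$$\iota(B_i)=\sum_{j=0}^nX^{p_{i,j}},\qquad\iota(k_i)=-X^{p_{i,0}+p_{i,n}}.\tag{5.2}$$

Put $X_{i,0}=X^{\varepsilon_{i,i+1}}$, and $X_{i,j}=X^{\chi_{i+1-j,i+1}}$ for $j\ge1$. As in [S], an arrow $u\to v$ contributes $-2$ to $\omega(u,v)$. By (4.1), the arrows are

- $\{a,b\}\to\{a-1,b\},\ \{a,b-1\},\ \{a+1,b+1\}$, with degenerate pairs omitted and loops and opposite arrows cancelled;
- $\{i+1,i+2\}\to X_{i,0}\to\{i,i+1\}$.

The form on $L$ also gives half-arrows $X_{i,0}\dashrightarrow X_{i+1,0}$. This is Song's quiver $\Sigma_n$ with his labelling, and (5.2) is the map of [S, Thm. 4.2].

Suppose $n=2m$ and $O$ is exceptional. Then $P_O$ consists of the $2m+1$ pairs $\{sm,(s+1)m\}$, which we number by $s\in\mathbb Z/(2m+1)$. In this numbering $s^+=s+2$. By (5.1), the restriction of $\chi_s$ to $P_O$ is $-\varepsilon_s+\varepsilon_{s+1}-\varepsilon_{s+2}$.

## 6. The embedding and its image

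Fix an orbit $O$. Let $\ell=|P_O|$, and let $d$ be the multiplier on $P_O$. Write $v|_O$ for the restriction of the coordinates of $v$ to $P_O$, and $\deg_Ov$ for their sum. Let $T^O$ be spanned by the $X^b$ with $b|_O=0$.

If $O$ is regular, number $P_O$ by $\mathbb Z/\ell$ with $s^+=s+1$. Then $\chi_s|_O=-\varepsilon_s-\varepsilon_{s+1}$. Put
$$t_s=X^{\varepsilon_s}+X^{\varepsilon_s+\chi_s}.$$
If $O$ is exceptional, use the numbering of §5 and put
$$t_s=X^{\varepsilon_s}+X^{\varepsilon_s+\chi_s}+X^{\varepsilon_s+\chi_s+\chi_{s+1}}.$$

**Definition.** $A_O\subset T$ is the subalgebra generated by $T^O$ and $t_1,\dots,t_\ell$.

Let $u_s^0,u_s^1$, and in the exceptional case $u_s^2$, be the exponents of $t_s$ in the order written. Their restrictions to $P_O$ are $\varepsilon_s,\ -\varepsilon_{s+1}$ in the regular case. They are $\varepsilon_s,\ \varepsilon_{s+1}-\varepsilon_{s+2},\ -\varepsilon_{s+3}$ in the exceptional case.

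For $0\ne x\in T$, let $\operatorname{top}x$ and $\operatorname{bot}x$ be the largest and smallest values of $\deg_O$ on the exponents of $x$.

**Lemma 6.1.**

(a) *The products $t_1^{a_1}\cdots t_\ell^{a_\ell}X^b$, with $a\in\mathbb N^\ell$ and $b|_O=0$, form a basis of $A_O$. The algebra $A_O$ is noetherian.*

(b) *Every nonzero $x\in A_O$ satisfies $\operatorname{top}x+\operatorname{bot}x=0$.*

(c) *$A_O\subset g_{\chi_k}(T)$ for all $k\in P_O$.*

*Proof.* By (4.1), $T^O$ commutes with all $X^{\chi_s}$. So its monomials commute with each $t_s$ up to a scalar.

Given $s,s'$, let $1_j$ be 1 if $s'-s\equiv j\pmod\ell$, and 0 otherwise. For $s\ne s'$ put
$$\omega_0=\omega(\varepsilon_s,\varepsilon_{s'}),\qquad M_{\alpha\beta}=\big(\omega(u_s^\alpha,u_{s'}^\beta)-\omega_0\big)/2d .$$
By (4.1), in the regular and exceptional cases respectively,
$$M=\begin{pmatrix}0&1_{-1}\\-1_1&0\end{pmatrix},\qquad M=\begin{pmatrix}0&1_{-2}&1_{-2}+1_{-3}-1_{-1}\\-1_2&1_{-1}-1_1&1_{-2}\\1_1-1_2-1_3&-1_2&0\end{pmatrix}.\tag{6.1}$$
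All entries lie in $\{0,\pm1\}$, so
$$q^{-\omega_0/2}t_st_{s'}-q^{\omega_0/2}t_{s'}t_s=(q^d-q^{-d})\sum M_{\alpha\beta}X^{u_s^\alpha+u_{s'}^\beta}.$$

In the regular case the right side lies in $T^O$. In the exceptional case the two terms with $1_1$ cancel. The three terms with $1_2$ sum to an element of $T^Ot_{s+1}$. The term with $1_3$ lies in $T^O$. The terms with negative indices behave symmetrically.

Thus products can be reordered modulo products with fewer factors $t_s$, and the ordered products span.

An ordered product is a power of $q^{1/2}$ times $X^{a+b}$, plus monomials whose exponents are obtained by adding some $\chi_s$. It has a unique monomial of top degree $\sum a_s$ and a unique monomial of bottom degree $-\sum a_s$. Either monomial determines $(a,b)$. This proves independence and (b). Filtering by the number of factors $t_s$ gives an iterated skew polynomial ring over $T^O$, so $A_O$ is noetherian.

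For (c), we may assume $\ell>1$, since otherwise $g_{\chi_k}$ is the identity. Take $k=s'$ and $m(v)=v_k-v_{k^+}$. Monomials with $m\le0$ lie in $g_{\chi_k}(T)$. On the exponents of $t_s$, the values of $m$ are
$$(1_0-1_{-1},\ 1_0-1_1)\qquad\text{or}\qquad(1_0-1_{-2},\ 1_0+1_1-1_{-1}-1_2,\ 1_1-1_3).$$
Positive values occur only in a pair $X^v+X^{v+\chi_k}$ with $m=1$. Such a pair lies in $g_{\chi_k}(T)$ by (2.2). ∎

**Proposition 6.2.** *For suitable $\varsigma_i\in\mathbb F^\times$, we have $\iota(\widetilde U^\imath)\subset A_O$ for every $O$.*

*Proof.* The Cartan generators map to $T^0\subset T^O$.

If $O$ is exceptional, use (5.2). The terms with $j=m-1,m,m+1$ sum to an element of $T^Ot_s$, where $s$ is the position $\{i+1-m,i+1\}$. The other terms lie in $T^O$.

Now let $O$ be regular, and write $\equiv$ for congruence modulo the subspace $A_O$. Note that
$$X^v+X^{v+\chi_k}\in A_O\qquad\text{whenever }v|_O=\varepsilon_k.\tag{6.2}$$
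For black $j$, Lemma 3.1 and Proposition 3.2(a) give
$$\iota(F_j)\equiv\delta_{j^*\in O}\big(X^{\rho(j)}+X^{\kappa_j'-\dot\lambda(j)}\big),\qquad\iota(E_j)\equiv\delta_{j\in O}\big(X^{\dot\rho(j)}+X^{\kappa_j-\lambda(j)}\big).$$
Both lie in $A_O$, by (6.2) and the table in §4.

Let $i$ be white. If $O$ is black, the same two results put $f_i$ and $\pi(E_{\tau i}K_i')$ in $A_O$. The element $x_iK_i'$ is a polynomial in $E_{\tau i}K'_i$ and the black $E_j$. Hence $\iota(B_i)\in A_O$.

Suppose $O$ is white, so that $T(\dot L)\subset T^O$. In (4.2) for $x=x_i$, only terms with $x'$ of black weight survive. In those terms $x''$ has weight $\alpha_{\tau i}+\gamma$, with $\gamma$ a sum of black simple roots.

*The terms with $\gamma\neq0$.* We have $D_j^Rx_i=0$ for black $j$, and $(1\otimes D_j^R)\Delta=\Delta D_j^R$. By (F1), $\Delta x_i$ has no component in $\mathbf f\otimes\mathbf f_\gamma$. By coassociativity, $1\otimes D^L_{\tau i}$ therefore kills its component in $\mathbf f\otimes\mathbf f_{\alpha_{\tau i}+\gamma}$. The other white $D^L_r$ kill that component by weight. Taking the $x'$ linearly independent, we get $e(x'')\in A_O$ from Proposition 3.2(b) and Lemma 3.1.

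It follows that
$$\iota(B_i)\equiv f_i-\varsigma_{\tau i}\dot f(y)e_{\tau i}X^{\kappa_{\tau i}+\kappa_i'},\qquad y=D^R_{\tau i}x_i.$$

*The element $\dot f(y)$ is a monomial.* By (F1), $y\ne0$, since all other $D_r^R$ kill $x_i$. Apply $D^R_{\tau i}$ to $\mathrm{ad}_j(x_i)=0$ and use (2.1). This gives
$$\theta_jy=q^{(\alpha_j,\alpha_{\tau i}-\alpha_i)}y\theta_j\qquad(j\in I_\bullet).$$
By (2.1) and (3.1), $X^{\dot\nu(\alpha_i)}\dot f(y)$ has weight zero and commutes with all $\dot f_j$. The $\dot f_j$ generate an algebra of Gelfand–Kirillov dimension $\operatorname{rk}\dot L$. By Lemma 2.1, the element is central in $T(\dot L)$. By the second line of (3.1), the only central monomial of weight zero is 1. Thus $\dot f(y)\doteq X^{-\dot\nu(\alpha_i)}$.

Let $k$ be the last position of $i^*$ in $P_1$. Define $\varsigma_{\tau i}$, independently of $O$, by
$$-\varsigma_{\tau i}\dot f(y)X^{-\lambda(\tau i)}X^{\kappa_{\tau i}+\kappa_i'}=X^{\rho(i)+\chi_k}.$$
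We have $i^*\in O$ if and only if $\tau i\in O$. Proposition 3.2(a) and (6.2) now give
$$\iota(B_i)\equiv\delta_{i^*\in O}\big(X^{\rho(i)}+X^{\rho(i)+\chi_k}\big)\equiv0.\qquad∎$$

By Lemma 6.1(c) and (F4),
$$\iota(\widetilde U^\imath)\subset\bigcap_OA_O\subset\mathcal O_q.\tag{6.3}$$

**Proposition 6.3.** *The map $\iota$ is injective, and its image is $\bigcap_OA_O$. Moreover $T=\iota(\widetilde U^\imath)\oplus T_-$, where $T_-$ is spanned by the $X^v$ with some $v_k<0$.*

*Proof.* Choose an integer $H$ larger than the height of every root. Grade $T$ by
$$\deg v=H\operatorname{ht}(\operatorname{wt}a)+\operatorname{ht}(\operatorname{wt}\dot a).$$
The top-degree part of $\iota(B_i)$ is $f_i$ for every $i\in I$. That of $\iota(E_j)$ is $\dot f_j$. So the top-degree part of $\iota(B_Jxh)$ is $f(\theta_J)\dot f(x)\iota(h)$. These elements are linearly independent by Proposition 3.2(b). By (F3), $\iota$ is injective.

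Order $\mathbb Z^P$ first by degree and then lexicographically. Every $\chi_k$ projects to a negative element. Indeed, a non-internal $\chi_k$ has negative degree, while an internal one has degree zero and first nonzero coordinate $-1$.

For $0\ne x=\sum_{a\in\mathbb Z^P}X^ah_a$ with $h_a\in T^0$, let $\operatorname{lead}x$ be the largest $a$ with $h_a\neq0$. By Lemma 6.1(a), if $x\in A_O$ then $\operatorname{lead}x$ is nonnegative on $P_O$. Hence
$$0\ne x\in\bigcap_OA_O\quad\Longrightarrow\quad\operatorname{lead}x\in\mathbb N^P.\tag{6.4}$$

Fix a weight $\gamma$ and a black weight $\gamma'$. The nonzero elements of $f(\mathbf f_\gamma)\dot f(\mathbf f_{\gamma'})$ are top-degree parts of elements of the image. So their leading exponents lie in $\mathbb N^P$. The number of distinct leading exponents equals the dimension of this space. By (F1), that is the number of elements of $\mathbb N^P$ with weights $(\gamma,\gamma')$.

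Thus, for every $a\in\mathbb N^P$, the image contains an element $X^a+(\text{smaller terms})$. Each $a\in\mathbb N^P$ has finitely many predecessors in $\mathbb N^P$, and the image contains $T^0$. Successive subtraction gives $T=\iota(\widetilde U^\imath)+T_-$. By (6.4), $T_-\cap\bigcap_OA_O=0$. Together with (6.3), this proves the remaining assertions. ∎

A central reduction is a quotient by an ideal generated by elements of $T^0$ that are central in $T$. This includes the reductions giving Letzter's ıquantum groups with parameters [WZ, §2.5]. Both summands in Proposition 6.3 are $T^0$-modules. So the reduced algebra embeds in the reduced torus, and hence in the reduction of $\mathcal O_q$. **This proves part (A).**

## 7. The Weyl group

Fix $O$ and write $A=A_O$. This is a noetherian domain, so it has a skew field of fractions $\mathbb A=\mathbb A_O\subset\mathbb T$. Put
$$Y_s=X^{\varepsilon_s},\qquad Z=X^{\varepsilon_1+\dots+\varepsilon_\ell},\qquad C=X^{c_O}.$$
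The function $\operatorname{top}+\operatorname{bot}$ is additive on products. By Lemma 6.1(b),
$$\operatorname{top}x+\operatorname{bot}x=0\qquad\text{for }0\ne x\in T\cap\mathbb A.\tag{7.1}$$
In particular $Z\notin\mathbb A$.

The basis of Lemma 6.1 is triangular over $\mathbb Z[q^{\pm1/2}]$, with units on the diagonal. So $A$ specialises to the polynomial ring $\bar A=\bar T^O[\bar t_1,\dots,\bar t_\ell]$. The residue field of $\mathbb A$ is $\operatorname{Frac}\bar A$, and (7.1) also holds after specialisation.

Consider the corresponding map of complex varieties
$$p:\operatorname{Hom}(\Lambda,\mathbb C^\times)\to\operatorname{Spec}(\bar A\otimes\mathbb C).$$
Let $D=\operatorname{diag}(X^{\chi_s})$, and let $\Pi$ be the cyclic matrix with entries 1 at $(s,s+1)$. In the regular and exceptional cases respectively, the matrix $(Y_s^{-1}Y_{s'}\,\partial\bar t_s/\partial Y_{s'})$ equals
$$1-D\Pi,\qquad\qquad(1+D\Pi)(1-D\Pi^2).\tag{7.2}$$
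Its determinant is $1-C$ in the first case. It is $(1+C)(1-C)$ in the second, because $\ell$ is then odd.

Take a point with $D=1$, or with $D=-1$ in the exceptional case. Such points exist by Lemma 4.1(b). By (7.2), the kernel of $dp$ there is spanned by $\sum_sY_s\,\partial/\partial Y_s$. This vector is transverse to the level set of $C$, since $\deg_Oc_O\ne0$.

**Lemma 7.1.** $T\cap\mathbb A=A$.

*Proof.* The divisors $C=\pm1$ are irreducible, because $c_O$ is primitive. By the transversality just proved, $p$ restricted to each component of its critical locus is somewhere an immersion. Hence $p$ maps no divisor into a subset of codimension two.

Let $h/g\in\bar T$, with $g,h$ coprime in the factorial ring $\bar A$. A component of $\{g=0\}$ in the torus would map into $\{g=h=0\}$, which is impossible. So $g$ is a monomial. By the specialised form of Lemma 6.1(b), it has degree zero. It therefore lies in $\bar T^O$ and is a unit of $\bar A$. Thus $\bar T\cap\operatorname{Frac}\bar A=\bar A$.

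Now let $x\in T\cap\mathbb A$. Subtract basis elements of $A$, in decreasing order of $\deg_O$, until no exponent $v$ of $x$ satisfies $v|_O\ge0$. If the remainder is nonzero, scale it to have valuation zero. Its specialisation is then a nonzero element of $\bar A$ with no such exponent. This is impossible, since the top-degree exponents of an element of $\bar A$ are nonnegative on $P_O$. ∎

**Proposition 7.2.** *We have $\mathbb T=\mathbb A\oplus\mathbb AZ$. There is an involution $s_O$ of $\mathbb T$ with fixed skew field $\mathbb A$. It satisfies $s_O(Z)=ZC$ if $O$ is regular, and $s_O(Z)=ZC^2$ if $O$ is exceptional.*

*Proof.* **Step 1: $\mathbb T=\mathbb A[Z]$, of left dimension 2 or 3.**

Below, $b,b',b''$ denote units of $T^O$. In the regular case the definition of $t_s$ gives
$$Y_sY_{s+1}=t_sY_{s+1}-b.$$
In the exceptional case $Y_{s+2}$ commutes with $X^{\chi_{s+1}}$. Hence $t_sY_{s+2}=Y_sY_{s+2}+b(t_{s+1}-b'Y_{s+4}^{-1})$, and so
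$$Y_sY_{s+2}Y_{s+4}=t_sY_{s+2}Y_{s+4}-b\,t_{s+1}Y_{s+4}+b''.$$

Let $\eta=1$ in the regular case and $\eta=2$ in the exceptional case. Fix $s$, and define $y_0=1$ and $y_{j+1}=Y_{s-\eta j}\,y_j$. The recurrences show that the left $A$-module $V=\sum_jAy_j$ is generated by $\eta+1$ elements.

We have $Zy_j\doteq y_{j+\ell}$. Also $Z$ normalises $A$, since it commutes with all $X^{\chi_s}$. Therefore $\mathbb A[Z]=\sum_j\mathbb AZ^j$ is a domain contained in $\mathbb AV$. It has finite dimension over $\mathbb A$, so it is a skew field, and $\mathbb AV$ is a left vector space over it.

Since $\dim_{\mathbb A}\mathbb A[Z]\ge2$ and $\dim_{\mathbb A}\mathbb AV\le3$, we get $\mathbb AV=\mathbb A[Z]$. Thus every $Y_s$ lies in $\mathbb A[Z]$, and $\mathbb A[Z]=\mathbb T$. In the regular case the dimension is 2.

Once the dimension is 2, any nontrivial automorphism fixing $\mathbb A$ has fixed skew field exactly $\mathbb A$.

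**Step 2: the regular reflection.**

Put $\psi_j=\chi_j+\dots+\chi_\ell$, so that $\omega(v,\psi_j)=2d(v_1-v_j)$. Let $A^{(j)}$ be generated by

- the monomials $X^v$ with $v_1=\dots=v_j=0$;
- the elements $t_1,\dots,t_{j-1}$ and $Y_j+X^{\varepsilon_j+\psi_j}$.

Then $A^{(\ell)}=A$. For $j\ge2$, the map $g_{\psi_j}^{-1}$ fixes the listed monomials. By (2.2), it sends $Y_j+X^{\varepsilon_j+\psi_j}$ to $Y_j$, and
$$t_s\longmapsto t_s+\delta_{s,1}X^{\varepsilon_1+\psi_j}+\delta_{s,j-1}X^{\varepsilon_{j-1}+\psi_{j-1}}\qquad(s<j).$$
The exponents $\varepsilon_j$, $\varepsilon_1+\psi_j$ and $\varepsilon_{j-1}+\chi_{j-1}$ vanish at positions $1,\dots,j-1$. Hence $g_{\psi_j}^{-1}(A^{(j)})\subset A^{(j-1)}$.

The algebra $A^{(1)}$ is fixed by the involution $r:X^v\mapsto X^{v+v_1c_O}$. This is an automorphism because $C$ is central. Put
$$G=g_{\psi_\ell}\circ\dots\circ g_{\psi_2},\qquad s_O=G\,r\,G^{-1}.$$
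Then $s_O$ fixes $A$. Since $G$ fixes $Z$ and $C$, we have $s_O(Z)=ZC$.

**Step 3: the exceptional reflection.**

Here $c_O|_O=-\sum_s\varepsilon_s$, so $C^{-1}$ is a unit of $T^O$ times $Z$. Let $\mathsf P\in\mathbb A[z]$ be the monic minimal polynomial of the central element $C^{-1}$. Its degree is $\dim_{\mathbb A}\mathbb T\in\{2,3\}$.

*The coefficients of $\mathsf P$ lie in $\mathbb F(C)$.* By uniqueness, they are fixed by every automorphism preserving $\mathbb A$ and fixing $C$. Conjugation by $\mathbb A^\times$ shows that they are central in $\mathbb T$. The centre of the skew field of a quantum torus is generated by the central monomials.

Next, a character $\Lambda\to\mathbb Q^\times$ trivial on $\chi_1,\dots,\chi_\ell$ acts on $T$ by rescaling monomials. This action preserves $A$ and fixes $C$. So the coefficients are rational functions of the central monomials with exponents in $\sum_s\mathbb Z\chi_s$. By (4.1), these monomials are the powers of $C$.

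*The coefficients lie in $\mathbb F[C^{\pm1}]$.* The module $A[C^{-1}]\subset V$ is finitely generated, since $A$ is noetherian. So $C^{-1}$ is a root of a monic $\mathsf Q\in A[z]$, and $\mathsf Q=\mathsf R\mathsf P$. Long division shows that $\mathsf R$ has coefficients in $T\cdot\mathbb F(C)$.

Apply the $\mathbb F(C)$-linear projection $T\cdot\mathbb F(C)\to\mathbb F(C)$ that kills all monomials other than powers of $C$. We find that $\mathsf P$ divides a monic polynomial over $\mathbb F[C^{\pm1}]$. Gauss's lemma gives the claim.

*The degree is 2.* The polynomial $\mathsf P$ is the minimal polynomial of $C^{-1}$ over the field $\mathbb F(C)\cap\mathbb A$. Choose a nonconstant coefficient $\varphi$. By the usual proof of Lüroth's theorem, any such coefficient generates that field. So the degree of $\varphi$ as a rational function of $C$ equals $\deg\mathsf P$.

By (7.1), the Laurent polynomial $\varphi$ has poles of equal order at $0$ and $\infty$. Its degree is therefore even. Hence $\deg\mathsf P=2$, and $\varphi=aC^{-1}+a_0+a'C$ with $a,a'\in\mathbb F^\times$.

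By Lemma 7.1, $\varphi\in A$. Its top monomial shows that $\varphi$ is a unit of $T^O$ times $t_1\cdots t_\ell$, plus products with fewer factors. The top and bottom monomials of the first product have equal coefficients, because $M_{22}=0$ in (6.1). Thus $a=a'$, and
$$\mathbb T\cong\mathbb A[z]\big/\big(z^2-(C+C^{-1})z+1\big).$$
Exchanging the two central roots defines $s_O$. It sends $Z$ to $ZC^2$. ∎

**Proposition 7.3.** *The involutions $s_O$ generate a group $\Gamma$ isomorphic to $W^\sigma$, and they correspond to its simple reflections.*

*Proof.* Neither $Z$ nor $s_O(Z)$ specialises into $\operatorname{Frac}\bar A$. So for $x,y\in\mathbb A$, both $x+yZ$ and $x+y\,s_O(Z)$ have valuation $\min(\operatorname{val}x,\operatorname{val}y)$. Thus $s_O$ preserves the valuation. It also follows that $p$ has degree two, and that $s_O$ specialises to its birational deck involution $\bar s_O$.

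Let $\bar\Gamma$ be the group generated by the $\bar s_O$. The group $\Gamma$ fixes $\iota(\widetilde U^\imath)$, which has Gelfand–Kirillov dimension $\operatorname{rk}\Lambda$ by (F3) and injectivity. By Lemma 2.1, $\mathbb Q(\Lambda)$ is finite over the field $\mathbb K$ generated by the specialisations of $\iota(\widetilde U^\imath)$. Hence $\bar\Gamma$ is finite.

The map $\Gamma\to\bar\Gamma$ is injective. Indeed, suppose $\gamma\ne1$ is in its kernel. Let $j\ge1$ be the least valuation of $\gamma x-x$ as $x$ runs over the valuation ring. Then
$$\bar x\longmapsto\overline{\hbar^{-j}(\gamma x-x)}$$
is a nonzero derivation of $\mathbb Q(\Lambda)$ vanishing on $\mathbb K$. This is impossible in characteristic zero.

Consider the identity point of the complex torus. Near it, the Jacobian of $p$ vanishes to first order along $C=1$, and the kernel of $dp$ is transverse to that hypersurface. So $p$ is a fold: in suitable local analytic coordinates it is $(x,y)\mapsto(x^2,y)$. Since $p$ has degree two, $\bar s_O$ is $(x,y)\mapsto(-x,y)$ in these coordinates.

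Thus all $\bar s_O$ are regular at the identity point and fix it. On the cotangent space $\Lambda\otimes\mathbb C$ they act by
$$v\longmapsto v-2\,\frac{\deg_Ov}{\deg_Oc_O}\,c_O.\tag{7.3}$$
A finite group of birational transformations, regular at a smooth fixed point, acts faithfully on the cotangent space there.

By Lemma 4.1(c),
$$\frac{\deg_Oc_{O'}}{\deg_Oc_O}=\frac{(\alpha_O,\alpha_{O'})}{(\alpha_O,\alpha_O)}.$$
This matrix is invertible. So $\Lambda\otimes\mathbb C$ is the direct sum of the span of the $c_O$ and a subspace fixed by $\bar\Gamma$. Under $c_O\mapsto\alpha_O$, the maps (7.3) become the orthogonal reflections in the $\alpha_O$. These are the simple reflections of $W^\sigma$ in its faithful action on the $\sigma$-fixed subspace [St, 1.32]. ∎

**Proof of part (B).** By Proposition 7.2, Lemma 7.1 and Proposition 6.3,
$$T^{W^\sigma}=\bigcap_O(T\cap\mathbb A_O)=\bigcap_OA_O=\iota(\widetilde U^\imath).$$
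By (6.3) this algebra lies in $\mathcal O_q\subset T$. So it also equals $\mathcal O_q^{W^\sigma}$. ∎

**Proof of the Corollary.** By [S, Cor. 4.14], Song's integral form is the intersection of $\widetilde U^\imath_n$ with the integral cluster algebra $\mathcal O_q(\mathcal X_{|\Sigma_n|})$. Part (1) follows from (B) and §5.

By Lemma 2.1, central elements of $\iota(\widetilde U^\imath)$ are central in $T$. So (B) gives the description of the centre in part (2). By (4.1), a central monomial is a unit of $T^O$ times a power of $Z$. Proposition 7.2 then shows that $s_O$ acts on its exponent by (7.3). ∎
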